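# Curvature-dimension without non-branching: equivalence, tensorization and the Lévy–Gromov inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three theorems on synthetic Ricci curvature bounds with no assumption on the branching of geodesics. The reduced, entropic, Sturm and Lott–Villani curvature-dimension conditions coincide for all $K\in\mathbb R$ and $1<N<\infty$. The product of a $CD(K,N_1)$ space and a $CD(K,N_2)$ space is $CD(K,N_1+N_2)$. The sharp isoperimetric inequalities of Lévy–Gromov and E. Milman hold in every compact $CD(K,N)$ space.

## 1. Introduction

### Definitions

Throughout, $(X,d,m)$ is a proper geodesic space with a Radon measure of full support. For $N<\infty$ each condition below forces $\operatorname{spt}m$ to be proper and geodesic. For $N=\infty$ properness is an assumption. As in [BS] and [V], the conditions are tested on compactly supported measures.

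A *plan* is a finite, compactly supported measure $\pi$ on constant-speed geodesics $\gamma:[0,1]\to X$ whose endpoint coupling is optimal for $d^2$. We write $\pi_t$ for its marginal at time $t$ and $\ell$ for the speed of $\gamma$. Entropy has the concave sign:
$$H(\mu\,|\,\mathfrak n)=-\int\log\frac{d\mu}{d\mathfrak n}\,d\mu,\qquad H(\mu)=H(\mu\,|\,m).$$
It equals $-\infty$ if $\mu\not\ll\mathfrak n$.

Let $t\mapsto\sigma^{(t)}_{K,N}(\ell)$ solve $\sigma''+(K\ell^2/N)\sigma=0$ with $\sigma(0)=0$ and $\sigma(1)=1$. It is set to $+\infty$ if $K\ell^2\ge N\pi^2$. Put
$$n=N-1,\qquad \tau^{(t)}_{K,N}=t^{1/N}\big(\sigma^{(t)}_{K,n}\big)^{n/N}.$$

Each of the following conditions asks that any two compactly supported probabilities $\mu_i=\rho_im$ be joined by a plan $\pi$ satisfying the stated inequality for all $t\in(0,1)$. Here $\rho_t$ is the density of the absolutely continuous part of $\pi_t$.

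* **$CD(K,N)$** (Sturm [S]). For all $N'\ge N$,
$$\int\rho_t^{1-1/N'}dm\ge\int\Big[\tau^{(1-t)}_{K,N'}(\ell)\rho_0(\gamma_0)^{-1/N'}+\tau^{(t)}_{K,N'}(\ell)\rho_1(\gamma_1)^{-1/N'}\Big]d\pi .$$
* **$CD^*(K,N)$** (Bacher–Sturm [BS]). The same holds with $\sigma$ in place of $\tau$.
* **$CD^e(K,N)$** (Erbar–Kuwada–Sturm [EKS]). For endpoints of finite entropy, with $W=W_2(\mu_0,\mu_1)$,
$$e^{H(\pi_t)/N}\ge\sigma^{(1-t)}_{K,N}(W)e^{H(\mu_0)/N}+\sigma^{(t)}_{K,N}(W)e^{H(\mu_1)/N}.$$
* **$CD^{LV}(K,N)$** (Lott–Villani [LV1, LV2, V]). We have $\pi_t\ll m$, and for every concave nondecreasing $\Phi$ on $(0,\infty)$ the following holds with $\theta=t$:
$$\int\Phi(\rho_t^{-1/N})\,d\pi_t\ge\int\bigg[(1-\theta)\Phi\bigg(\frac{\tau^{(1-t)}_{K,N}(\ell)}{(1-\theta)\rho_0(\gamma_0)^{1/N}}\bigg)+\theta\,\Phi\bigg(\frac{\tau^{(t)}_{K,N}(\ell)}{\theta\,\rho_1(\gamma_1)^{1/N}}\bigg)\bigg]d\pi.\tag{$\star$}$$
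This is the usual inequality for $U\in\mathcal{DC}_N$, written with $\Phi(y)=-y^NU(y^{-N})$.

Both $CD(K,\infty)$ and $CD^e(K,\infty)$ mean $H(\pi_t)\ge(1-t)H(\mu_0)+tH(\mu_1)+\frac K2t(1-t)W^2$.

### Previous results

The implications $CD^{LV}\Rightarrow CD\Rightarrow CD^*$ are elementary. For *essentially non-branching* spaces, $CD^e\Leftrightarrow CD^*$ is proved in [EKS]. In the same class, $CD^*\Rightarrow CD$ is the theorem of Cavalletti–Milman [CMi], extended to infinite measures by Li [Li], and the sharp isoperimetric inequality is due to Cavalletti–Mondino [CMo]. Tensorization is treated for non-branching spaces in [S, BS, DS] and for $RCD$ spaces in [AGS, EKS].

Branching does occur in $CD$ spaces [O, Ma], and non-branching is not stable under limits. Rajala [R1] asked whether the local-to-global property, tensorization, the measure contraction property, and the sharp Bishop–Gromov and Poincaré inequalities for $CD^*$ spaces really require non-branching. He also asked whether Sturm's condition implies that of Lott and Villani [R2, §1]. He later showed that the local-to-global property fails [R3]. To our knowledge the other questions have remained open. We answer all of them.

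### New results

**Theorem A.** For $K\in\mathbb R$ and $1<N<\infty$,
$$CD^*(K,N)\iff CD^e(K,N)\iff CD(K,N)\iff CD^{LV}(K,N).$$
Under these conditions, a single plan satisfies $(\star)$ for all $t,\theta\in(0,1)$ and all $\Phi$.

Consequently every $CD^*(K,N)$ space satisfies Ohta's $MCP(K,N)$, by [R2]. It also satisfies the sharp Brunn–Minkowski, Bishop–Gromov and Bonnet–Myers inequalities, by [S], and the sharp Lichnerowicz inequality, by [LV2]. Singular endpoints are covered by [V, Corollary 29.23].

**Theorem B.** Let $N_1,N_2\in(1,\infty]$. If $X$ is $CD(K,N_1)$ and $Y$ is $CD(K,N_2)$, then $\big(X\times Y,\sqrt{d_X^2+d_Y^2},\,m_X\otimes m_Y\big)$ is $CD(K,N_1+N_2)$.

For the third theorem, let $m^+(E)=\liminf_{\varepsilon\downarrow0}(m(E^\varepsilon)-m(E))/\varepsilon$, where $E^\varepsilon$ is the open $\varepsilon$-neighbourhood of $E$. Let $\mathcal I_{K,N,D}(v)$ be the model profile of [Mi, CMo]. It is the infimum of the boundary measures of sets of measure $v$ in intervals of length at most $D$ carrying a $CD(K,N)$ probability measure.

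**Theorem C.** Let $X$ be $CD(K,N)$ with $1<N<\infty$, $m(X)=1$ and $\operatorname{diam}X\le D<\infty$. Let $A,B$ be closed sets of positive measure with $d(A,B)\ge\varepsilon>0$. Then there are an interval $[r_-,r_+]\supset[0,\varepsilon]$ of length at most $D$ and a probability density $Z^n$ on it, with $Z\ge0$ and $Z''+\frac KnZ=0$, such that
$$m(A)\le\int_{r_-}^0Z^n,\qquad m(B)\le\int_\varepsilon^{r_+}Z^n.$$
In particular, $m^+(E)\ge\mathcal I_{K,N,D}(m(E))$ for every Borel set $E$.

For $K>0$ and $D=\pi\sqrt{n/K}$, this is the Lévy–Gromov inequality.

### Methods

In a branching space the curvature inequality cannot be localized to single geodesics, so we choose good plans instead. Rerouting and entropy-extremal midpoints come from [R1, R2]. For Theorem B we combine them with a new entropy inequality for optimal couplings on products (§3).

For Theorem A we attach a volume to each particle and prove a Hall-type theorem saying that these volumes can be packed into $m$ (§4). We then separate the direction of motion from the other $N-1$ directions (§5) and recombine them (§6). The level sets, change of variables and monotonicity in §5 originate in [CMi], and we reprove what we use. Varying the thickness of slabs is a device from [CS, CMo].

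Theorem C follows Gromov's strategy of studying an extremal configuration [G, Mi]. A minimum-cut argument, in the spirit of Plünnecke's inequality [P], replaces the Heintze–Karcher comparison (§7).

## 2. Conventions

We use the following standard facts; see [V, Chapters 4, 5, 7 and 29].

Plans with given endpoint measures form a compact convex set. A bounded nonnegative function times a plan is a plan.

A *rerouting* of $\pi$ is a plan with the same endpoint measures. We may also reroute on $[r,r']\subset[0,1]$, by gluing in any plan from $\pi_r$ to $\pi_{r'}$, conditionally independently at the junctions. The result is again a plan, so the glued pieces have equal speeds.

On probabilities supported in a fixed compact set, $H$ is bounded above and upper semicontinuous. The same holds for $\int\Phi(\rho^{-1/N})d\mu$ when $\Phi$ is bounded, continuous, concave and nondecreasing on $[0,\infty)$. Here the integrand is $\Phi(0)$ on the singular part.

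When endpoints depend measurably on a parameter, a plan with maximal midpoint entropy can be chosen measurably. We use this whenever we apply a midpoint inequality to conditional measures.

## 3. Tensorization

We prove Theorem B for $CD^e$. The stated version then follows from Theorem A, whose proof does not use this section. In this section $H(x,y)$ is the entropy of the law of a random point $(x,y)$, relative to $m_X\otimes m_Y$.

**Lemma 3.1.** Any two compactly supported probabilities of finite entropy on $X\times Y$ have an optimal coupling $(x_0,y_0),(x_1,y_1)$ such that
$$H(x_1,y_0)+H(x_0,y_1)\ge H(x_0,y_0)+H(x_1,y_1).$$

*Proof.* We first prove the inequality for finitely supported measures and Shannon entropy $S$. Choose an optimal coupling with maximal joint entropy $S_*$.

The constraints and the cost depend only on the laws of the four pairs $(x_0,y_0)$, $(x_1,y_1)$, $(x_0,x_1)$ and $(y_0,y_1)$. Making $x_0$ and $y_1$ conditionally independent given $(x_1,y_0)$ preserves these four laws. By maximality, they are already conditionally independent. Likewise $x_1$ and $y_0$ are conditionally independent given $(x_0,y_1)$. Thus
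$$\begin{aligned}S(x_1,y_0)&=S(x_0,y_0,x_1)+S(x_1,y_1,y_0)-S_*,\\ S(x_0,y_1)&=S(x_0,y_0,y_1)+S(x_1,y_1,x_0)-S_*.\end{aligned}$$
Add these identities. By submodularity, the first terms on the right sum to at least $S_*+S(x_0,y_0)$, and the second terms sum to at least $S_*+S(x_1,y_1)$. This proves the discrete inequality.

In general, partition the projections of the supports into finitely many small cells, and collapse each cell to one of its points. Apply the discrete inequality. Then spread each of the four pair laws in it uniformly over the product cells, with respect to $m_X\otimes m_Y$. This adds to $S(x_i,y_j)$ the quantity
$$\mathbb E\log m_X(\text{cell of }x_i)+\mathbb E\log m_Y(\text{cell of }y_j).$$
These additions cancel between the two sides. By Jensen's inequality, the two entropies on the right are at least those of the original measures.

Let the mesh tend to zero. A subsequence of the couplings converges to an optimal coupling, and upper semicontinuity handles the left side. ∎

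Define
$$\Gamma_N(p,w)=N\log\cosh\frac pN-N\log\cos\Big(\tfrac12\sqrt{w/N}\Big),\qquad \Gamma_\infty(p,w)=\frac w8.$$
The cosine is hyperbolic for $w<0$, and $\Gamma_N=+\infty$ for $w\ge N\pi^2$. The inequality defining $CD^e(K,N)$ at $t=\frac12$ is
$$H(\pi_{1/2})\ge\frac{H(\mu_0)+H(\mu_1)}2+\Gamma_N\Big(\frac{H(\mu_1)-H(\mu_0)}2,KW^2\Big).\tag{3.1}$$
Conversely, the existence of such midpoints implies $CD^e(K,N)$. This follows by dyadic iteration, the addition formula for $\sigma$ (as in [R1, §3.1]), and upper semicontinuity.

The function $\Gamma_N$ is $1$-Lipschitz in $p$. It is convex, by the product formula for the cosine. Moreover $\Gamma_N(p,w)=N\Gamma_1(p/N,w/N)\ge\Gamma_\infty(p,w)$. Hence, for $N=N_1+N_2$,
$$\Gamma_{N_1}(p,w)+\Gamma_{N_2}(p',w')\ge\Gamma_N(p+p',w+w').\tag{3.2}$$

*Proof of Theorem B for $CD^e$.* Call the endpoints $\mu_0,\mu_2$, and let $W$ be their distance. Let $Q$ be a product of closed balls, each containing all geodesics between the corresponding projections of the supports. Put
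$$c(\nu)=W_2^2(\mu_0,\nu)+W_2^2(\nu,\mu_2).$$
Then $c(\nu)\ge W^2/2$, with equality exactly for midpoints.

Let $\nu_M$ maximize $H-Mc$ among probabilities on $Q$. Measures of finite entropy are dense and $H$ is bounded above. So $H(\nu_M)$ is finite, and $c(\nu_M)\to W^2/2$ as $M\to\infty$.

Glue two couplings from Lemma 3.1 to obtain $(x_i,y_i)$, $i=0,1,2$, with laws $\mu_0,\nu_M,\mu_2$. Write $H_{ij}=H(x_i,y_j)$. Then
$$\delta_1=H_{10}+H_{01}-H_{00}-H_{11}\ge0,\qquad\delta_2=H_{21}+H_{12}-H_{11}-H_{22}\ge0,$$
and all these entropies are finite. Split $c(\nu_M)=c_X+c_Y$ according to the two factors.

Conditionally on $y_1$, choose a midpoint satisfying (3.1) in $X$ between the laws of $x_0$ and $x_2$. Together with $y_1$, this defines a probability $\nu'$ on $Q$. Let $w_X$ be the mean squared Wasserstein distance between the two conditional laws. Then
$$W^2/2\le c(\nu')\le w_X/2+c_Y,\qquad w_X/2\le c_X.\tag{3.3}$$
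Thus $c(\nu')\le c(\nu_M)$, and maximality gives $H(\nu')\le H_{11}$. The chain rule for entropy and Jensen's inequality yield
$$H_{11}\ge\tfrac12(H_{01}+H_{21})+\Gamma_{N_1}\big(\tfrac12(H_{21}-H_{01}),Kw_X\big).$$
Exchanging the factors gives
$$H_{11}\ge\tfrac12(H_{10}+H_{12})+\Gamma_{N_2}\big(\tfrac12(H_{12}-H_{10}),Kw_Y\big).$$
Add these inequalities and use (3.2). With $w=w_X+w_Y$,
$$\begin{aligned}H_{11}&\ge\frac{H_{00}+H_{22}}2+\frac{\delta_1+\delta_2}2+\Gamma_N\Big(\frac{H_{22}-H_{00}+\delta_2-\delta_1}2,Kw\Big)\\&\ge\frac{H_{00}+H_{22}}2+\Gamma_N\Big(\frac{H_{22}-H_{00}}2,Kw\Big).\end{aligned}$$
By (3.3) and its analogue for $Y$, we have $W^2-c(\nu_M)\le w/2\le c(\nu_M)$. Hence $w\to W^2$. Any limit point of $\nu_M$ is therefore a midpoint satisfying (3.1). ∎

## 4. Packing volumes along a plan

Let $(x,v)$ be a variable with values in $X\times(0,\infty)$, defined under a finite measure $\Pi$. We say that it **fits** a measure $\mathfrak n$ if
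$$\int v\,1_B(x)\,d\Pi\le\mathfrak n(B)\quad\text{for all Borel sets }B.$$
Think of $v$ as volume per unit mass. If $x$ has law $\rho\mathfrak n$, then $(x,1/\rho(x))$ fits $\mathfrak n$.

Conversely, if $(x,v)$ fits $\mathfrak n$, then $x$ has a law of the form $\rho\mathfrak n$, and $\mathbb E[v|x]\le1/\rho(x)$. So for concave nondecreasing $F$,
$$\int F(1/\rho(x))\,d\Pi\ge\int F(v)\,d\Pi.\tag{4.1}$$
Fitting a fixed measure is preserved under weak limits.

A *marked plan* is a measure on triples $(\gamma,v_0,v_1)$, with $v_i>0$, whose first marginal is a plan. A *marked rerouting* of it is a marked plan with the same laws of $(\gamma_0,v_0)$ and $(\gamma_1,v_1)$. Every rerouting lifts to a marked one: attach the marks using their conditional laws at the endpoints.

Fix $t\in(0,1)$. A plan is **trapped** by a Borel set $B$ if every rerouting satisfies $\gamma_t\in B$ almost everywhere. If $\pi$ is trapped by $B$ and $\pi'\le C\pi$, then $\pi'$ is also trapped by $B$. Indeed, a rerouting $\pi''$ of $\pi'$ gives the rerouting $\pi+(\pi''-\pi')/C$ of $\pi$.

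**Proposition 4.1.** Let $p\ge1$, $\alpha,\beta>0$, and $J(v_0,v_1)=(\alpha v_0^{1/p}+\beta v_1^{1/p})^p$. Let $\mathfrak n_0,\mathfrak n,\mathfrak n_1$ be Radon measures. Let $\mathcal C$ be the class of plans dominated by a multiple of some plan from $\mu_0$ to $\mu_1$. Assume:

> **(T)** If a probability $\pi\in\mathcal C$ is trapped by $B$, and $\pi_i\le\mathfrak n_i/b_i$ for constants $b_0,b_1>0$, then $\mathfrak n(B)\ge J(b_0,b_1)$.

Then every marked plan from $\mu_0$ to $\mu_1$ for which $(\gamma_i,v_i)$ fits $\mathfrak n_i$, $i=0,1$, has a marked rerouting for which $(\gamma_t,J(v_0,v_1))$ fits $\mathfrak n$.

*Proof.* The class $\mathcal C$ is closed under rerouting and under bounded reweighting. Call a marked plan *admissible* if its underlying plan is in $\mathcal C$ and its marked endpoints fit $\mathfrak n_0$ and $\mathfrak n_1$. Consider the inequality
$$\int J(v_0,v_1)\,d\Sigma\le\mathfrak n(B)\qquad\text{whenever $\Sigma$ is trapped by }B.\tag{4.2}$$

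*Step 1. If (4.2) holds for every restriction $\Sigma$ of every marked rerouting of an admissible $\Pi$, then $\Pi$ has the required rerouting.*

The marked reroutings of $\Pi$ form a compact convex set. On this set $\int J$ is bounded, because $J\le C(v_0+v_1)$. For $0\le\psi\in C_c(X)$, the functional $\int\psi(\gamma_t)J\,d\Pi'$ is affine and lower semicontinuous. By the minimax theorem, it suffices to show that its infimum is at most $\int\psi\,d\mathfrak n$.

Let $B_j=\{\psi>j\varepsilon\}$ for $j\ge1$. These sets are open, and only finitely many are nonempty. Choose a marked rerouting that minimizes the mass of $\{\gamma_t\in B_1\}$. By minimality, its restriction to that event is trapped by $B_1$. Reroute this restriction so as to minimize the mass passing through $B_2$, and continue in this way.

Later steps only reroute parts of plans that are already trapped. So the final marked plan $\Pi'$, restricted to $\{\gamma_t\in B_j\}$, is trapped by $B_j$ for every $j$. Since $\psi-\varepsilon\le\varepsilon\sum_j1_{B_j}\le\psi$, inequality (4.2) gives
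$$\int\psi(\gamma_t)J\,d\Pi'\le\int\psi\,d\mathfrak n+C\varepsilon.$$

*Step 2. Constant marks.* For constant marks, (4.2) is (T) after normalization. By Step 1, the conclusion holds for every admissible marked plan with constant marks.

*Step 3. Inequality (4.2) holds for every admissible $\Sigma$.*

By monotone convergence, we may assume that the marks are bounded away from $0$ and $\infty$. Replace $\Sigma$ by $v_0\Sigma$, and the marks by $(1,w)$ with $w=v_1/v_0$. This preserves admissibility, trapping and $\int J$. Now $w$ lies in a compact interval $I\subset(0,\infty)$. Write $M=|\Sigma|$ and $A=\int J(1,w)d\Sigma$.

Let $\mathcal S$ consist of the admissible marked plans that are trapped by $B$, have mass $M$, have marks $(1,w)$ with $w\in I$, and satisfy $\int J\ge A$. Choose $\Pi\in\mathcal S$ with $\int w^2d\Pi$ within $\eta$ of its infimum on $\mathcal S$. We claim that every such $\Pi$ satisfies
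$$\int|w-\bar w(\gamma_t)|^2d\Pi\le\eta,\qquad\text{where }\bar w(x)=\mathbb E[w\,|\,\gamma_t=x].\tag{4.3}$$

To see this, keep the law of $x=\gamma_t$. Given $x$, draw the past from $\Pi(\cdot|x)$. Independently draw the future from $(w/\bar w(x))\Pi(\cdot|x)$. Give the concatenated geodesic the marks $(1,\bar w(x))$.

The new plan is dominated by a multiple of the conditionally independent gluing of the past and future of $\Pi$. So it lies in $\mathcal C$ and is trapped by $B$. Its mass and its two volume-weighted endpoint measures are unchanged. By concavity of $J(1,\cdot)$, the integral $\int J$ has not decreased. The new marked plan thus belongs to $\mathcal S$. Its value of $\int w^2$ is smaller by exactly the left side of (4.3), which proves the claim.

Fix $\varepsilon>0$ and an integer $k\ge2$. Cut $I$ into intervals of length $\varepsilon/k$ and remove every $k$-th one. Choose the residue class so that the removed values of $w$ carry mass at most $M/k$. What remains consists of intervals $I_i$ of length at most $\varepsilon$, at mutual distance at least $\varepsilon/k$. Put $w_i=\inf I_i$.

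By Step 2, reroute the part $\{w\in I_i\}$ so that its time-$t$ marginal is at most $\mathfrak n/J(1,w_i)$. This preserves the law of $w$ and membership in $\mathcal S$. Hence (4.3) holds for the rerouted plan, with its own $\bar w$.

The sets
$$B_i=\{x\in B:\operatorname{dist}(\bar w(x),I_i)<\varepsilon/(2k)\}$$
are disjoint. By (4.3), the events $\{w\in I_i,\ \gamma_t\in B_i\}$ cover everything except a set of mass at most $M/k+4k^2\eta/\varepsilon^2$. Therefore
$$A\le\sum_i\mathfrak n(B_i)+C\big(M\varepsilon+M/k+4k^2\eta/\varepsilon^2\big),$$
where $C$ depends only on $J$ and $I$. Let $\eta\to0$, then $k\to\infty$, then $\varepsilon\to0$. We get $A\le\mathfrak n(B)$. ∎

**From here to the end of §6, $X$ satisfies $CD^*(K,N)$ or $CD^e(K,N)$, with $1<N<\infty$.**

Suppose that all plans from $\mu_0$ to $\mu_1$ have speeds in an interval $\Lambda$. Then (T) holds with all three measures equal to $m$ and
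$$p=N,\qquad\alpha\le\inf_\Lambda\sigma^{(1-t)}_{K,N},\qquad\beta\le\inf_\Lambda\sigma^{(t)}_{K,N}.\tag{4.4}$$
Indeed, for a probability concentrated on $B$, both $\int\rho^{1-1/N}dm$ and $e^{H/N}$ are at most $m(B)^{1/N}$. This instance of (T) is related to the strong Brunn–Minkowski inequality of [MPR].

Apply Proposition 4.1 with $v_i=1/\rho_i(\gamma_i)$ and $t=\frac12$. Use (4.1), the convexity of $\log J$ in $(\log v_0,\log v_1)$, and the bound $2\sigma^{(1/2)}_{K,N}(\ell)\ge e^{K\ell^2/(8N)}$. For endpoints of finite entropy, we obtain a midpoint $\nu$ with
$$H(\nu)\ge N\log\frac{e^{H(\mu_0)/N}+e^{H(\mu_1)/N}}2+\frac18\inf_{\ell\in\Lambda}K\ell^2.\tag{4.5}$$

**Lemma 4.2.** Let $(x,v)$ fit $m$, and let $\mu_0$ be the law of $x$. Let $\mu_1$ be any measure of the same mass, with $\operatorname{diam}(\operatorname{spt}\mu_0\cup\operatorname{spt}\mu_1)\le D$. There is a plan from $\mu_0$ to $\mu_1$, carrying a mark $v$, such that $(\gamma_0,v)$ has the given law and
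$$(\gamma_t,(1-t)^Cv)\text{ fits }m\quad\text{for all }t<1.$$
Here $C=C(K,N,D)$.

*Proof.* Choose $C$ with $\sigma^{(1-t)}_{K,N}(\ell)^N\ge(1-t)^C$ for all $t$ and all $\ell\le2D+1$. For a single $t$ and $\mu_1\ll m$, apply Proposition 4.1 with (4.4), and discard the contribution of $v_1$. Approximation removes the assumption $\mu_1\ll m$.

Now apply this repeatedly. From time $j/k$, move a fraction $1/(k-j)$ of the remaining way to $\mu_1$, keeping the mark attached. The factors multiply to $(1-j/k)^C$ at time $j/k$. Glue the pieces and let $k\to\infty$. ∎

## 5. Removing the direction of motion

In this section $N\ge2$, so $n\ge1$. We show that, after a change of reference measure, Proposition 4.1 applies with exponent $n$.

### 5.1. The geometry of the potential

Fix compactly supported probabilities $\mu_i=\rho_im$. Choose continuous Kantorovich potentials $\varphi_i$ on $\operatorname{spt}\mu_i$, with $\varphi_1(y)-\varphi_0(x)\le d(x,y)^2/2$. Let $G$ be the compact set of geodesics whose endpoints give equality. Every finite measure on $G$ is a plan, and its reroutings remain on $G$. Put
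$$f(r,x)=\min_y\Big[\varphi_0(y)+\frac{d(y,x)^2}{2r}\Big],\qquad\mathcal D=\{(r,\gamma_r):\gamma\in G,\ 0<r<1\}.$$
For $r<r'$ and $\gamma\in G$,
$$f(r',x')-f(r,x)\le\frac{d(x,x')^2}{2(r'-r)},\qquad f(r,\gamma_r)=\varphi_0(\gamma_0)+\frac{r\ell^2}2.\tag{5.1}$$
For all $r,r'\in(0,1)$ we also have
$$\varphi_1(\gamma_1)-\frac{(1-r)^2\ell^2}{2(1-r')}\le f(r',\gamma_r)\le\varphi_0(\gamma_0)+\frac{r^2\ell^2}{2r'}.\tag{5.2}$$
The two bounds agree to first order at $r'=r$. Thus $\partial_rf=-\ell^2/2$ on $\mathcal D$, and **the speed is a function $\ell(r,x)$ on $\mathcal D$**. It is continuous, since $G$ is compact. The quadratic error in (5.2) also shows that $r\mapsto\ell(r,x)^2$ is locally Lipschitz on its domain.

Each function $f(\cdot,x)$ is locally semiconcave, hence twice differentiable almost everywhere. Set $z=\ell^{-2}\partial_r^2f$ at the points of $\mathcal D\cap\{\ell>0\}$ where $f(\cdot,x)$ has a second-order expansion. Set $z=0$ elsewhere. By (5.2), $-1/(1-r)\le z\le1/r$.

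Call a time $r$ *good* if the expansion at $r$ exists for $m$-almost every $x$, and $r$ is a Lebesgue point of $r\mapsto z(r,\cdot)\in L^1(m)$. Almost every time is good. So for almost every pair $0<s<\frac12<s'<1$, all points of
$$\mathbb T=\{s+q(s'-s):q\in\mathbb Q\cap[0,1]\}$$
are good. Fix such a pair. For $s\le r\le s'$, define
$$\kappa=1-(r-s)z,\qquad\xi=\frac{1+(s'-r)z}{\kappa},\qquad\mathfrak n_r=\kappa(r,\cdot)\,m.$$
Both $\kappa$ and $\xi$ are bounded above and bounded away from zero. We have $\mathfrak n_s=m$, and
$$1/\kappa=1-q+q\xi\qquad\text{at }r=s+q(s'-s).\tag{5.3}$$
The *label* of $\gamma\in G$ is $a=f(s,\gamma_s)$. On $\mathcal D$ it is the function $a(r,x)=f(r,x)-(r-s)\ell^2/2$. Let $u_a$ be the distance from the set $\{f(s,\cdot)=a\}$.

**Lemma 5.1.**

1. Along any $\gamma\in G$, the function $\xi(r,\gamma_r)$ is nonincreasing on the times in $[s,s']$ where the second-order expansion exists.
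2. If $\gamma$ has label $a$, then $u_a(\gamma_r)=(r-s)\ell$ for $r\in[s,s']$. Suppose that $\gamma'$ also has label $a$, that $r'\in[s,s']$, and that $d(\gamma_r,\gamma'_{r'})=u_a(\gamma'_{r'})-u_a(\gamma_r)$. Then $\ell=\ell'$. Moreover, joining $\gamma|_{[0,r]}$ to $\gamma'|_{[r',1]}$ by any geodesic gives an element of $G$ with label $a$.
3. The map $\Psi(r,x)=(a(r,x),x)$ is injective on $\mathcal D'=\mathcal D\cap\{s\le r\le s',\ \ell>0\}$. It sends $\ell^2\kappa\,dr\,dm$ on $\mathcal D'$ to $da\,dm$ on $\Psi(\mathcal D')$.

*Proof.* (1) Assume $\ell>0$. Let $z,z'$ be the values along $\gamma$ at times $r<r'$. In the inequality of (5.1), keep the points $\gamma_r,\gamma_{r'}$ fixed and perturb the times by $\varepsilon$ and $w\varepsilon$. Comparing second-order terms gives
$$z'w^2-z\le(w-1)^2/(r'-r).$$
Take $w=1+(r'-r)z$, which is positive. We get $z'(1+(r'-r)z)\le z$, or equivalently $z'/\kappa'\le z/\kappa$. The claim follows because $\xi=1+(s'-s)z/\kappa$.

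(2) The formula for $u_a$ follows from (5.1). The joined curve has length $s\ell+(1-s)\ell'$. Hence
$$s\ell^2+(1-s)\ell'^2=2\big(\varphi_1(\gamma'_1)-\varphi_0(\gamma_0)\big)\le d(\gamma_0,\gamma_1')^2\le\big(s\ell+(1-s)\ell'\big)^2.$$
Strict convexity forces $\ell=\ell'$ and equality throughout.

(3) Injectivity is the case $\gamma_r=\gamma'_{r'}$ of (2). For fixed $x$, the function $a(\cdot,x)$ is Lipschitz on its domain in $[s,s']$. Almost everywhere on the section of $\mathcal D'$, its derivative is $-\ell^2+(r-s)\partial_r^2f=-\ell^2\kappa$. Apply the one-dimensional area formula and Fubini's theorem. ∎

### 5.2. A midpoint inequality in dimension $n$

Write $H_r(\nu)=H(\nu\,|\,\mathfrak n_r)$. Let $\Lambda$ be an interval with compact closure in $(0,\infty)$, and put $k=\inf_{\ell\in\Lambda}K\ell^2$.

**Lemma 5.2.** Let $r-h,r,r+h\in\mathbb T$, with $h>0$. Let $\eta$ be a probability on $G$ with speeds in $\Lambda$, and suppose that $\nu_\pm=\eta_{r\pm h}$ have finite entropy. Then $\nu_-$ and $\nu_+$ have a midpoint $\nu$ with
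$$e^{H_r(\nu)/n}\ge e^{kh^2/(2n)}\,\frac{L_-+L_+}2,\qquad\text{where }L_\pm=e^{H_{r\pm h}(\nu_\pm)/n}.$$

*Proof.* Put $L_0=(L_-+L_+)/2$. For a probability $\lambda$ on $\mathcal D'$, write $\widehat H(\lambda)=H(\lambda\,|\,\kappa\,dr\,dm)$.

We first record a consequence of goodness. Suppose the times charged by $\lambda^\delta$ are within $O(\delta)$ of some $r_*\in\mathbb T$, and $\widehat H(\lambda^\delta)\ge\log\delta-O(1)$. Then the densities of $\lambda^\delta$ with respect to $\delta^{-1}dr\,dm$ are uniformly integrable. Since $\log\kappa$ is bounded and $r_*$ is a Lebesgue point,
$$\int|\log\kappa(r',x)-\log\kappa(r_*,x)|\,d\lambda^\delta(r',x)\to0\qquad(\delta\to0).\tag{5.4}$$

*Thickening the endpoints.* Reroute $\eta$ on $[r-h,r]$ by Lemma 4.2, using the reciprocal density of $\nu_-$ as the mark. Do the same backwards on $[r,r+h]$.

Partition $\Lambda$ into finitely many intervals $\Lambda_i$ of length at most $\delta^2$, and choose $\ell_i\in\Lambda_i$. Draw $\gamma$ from $\eta$, and independently draw $\omega$ uniformly from $[0,1]$. If $\ell\in\Lambda_i$, set
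$$U_-=\ell_i\big(r-h-s+\delta L_-(1+\omega)\big),\qquad U_+=\ell_i\big(r+h-s-\delta L_+(2-\omega)\big).$$
Put $T_\pm=s+U_\pm/\ell$, and let $\lambda_\pm$ be the law of $(T_\pm,\gamma_{T_\pm})$.

For small $\delta$, these times lie in $(r-h,r+h)$, within $O(\delta)$ of the respective ends. Given $\gamma$, the time $T_\pm$ is uniform on an interval of length $\delta L_\pm(1+o(1))$. Lemma 4.2 and (4.1) therefore give
$$H(\lambda_\pm\,|\,dr\,dm)\ge H(\nu_\pm)+\log(\delta L_\pm)-o(1).$$
The spatial marginals of $\lambda_\pm$ converge weakly to $\nu_\pm$ and have bounded entropy. So they converge against bounded Borel functions. With (5.4), we obtain
$$\widehat H(\lambda_\pm)\ge H_{r\pm h}(\nu_\pm)+\log(\delta L_\pm)-o(1)=\log\delta+N\log L_\pm-o(1).\tag{5.5}$$

*Interpolating for each label.* Condition on $(a,i)$. The points $x_\pm=\gamma_{T_\pm}$ satisfy $u_a(x_\pm)=U_\pm$ and $d(x_-,x_+)=U_+-U_-$. Also, $U_+$ is an increasing affine function of $U_-$.

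The function $u_a$ is $1$-Lipschitz, and the monotone coupling is the unique optimal coupling on $\mathbb R$. Hence this conditional coupling is optimal. Moreover, *every* optimal coupling of the two conditional laws has the same affine relation between levels and satisfies $d(x_-,x_+)=u_a(x_+)-u_a(x_-)$. Its distances are $2h\ell_i+O(\delta)$.

By Lemma 5.1(3), the index $i$ is a function of $(a,x)$. The chain rule gives, for any $\lambda$ of finite entropy on $\mathcal D'$,
$$\widehat H(\lambda)=\mathbb E\,H\big(\operatorname{law}(x\,|\,a,i)\big)+H\big(\operatorname{law}(a,i)\,\big|\,da\otimes\text{counting}\big)-\mathbb E\log\ell^2.\tag{5.6}$$
In particular, the conditional endpoint entropies are finite almost everywhere.

For each $(a,i)$, choose a plan whose midpoint satisfies (4.5). By Lemma 5.1(2), each of its segments extends to an element of $G$ with label $a$, and with the same speed as the original geodesics through its endpoints. The midpoint of the segment is reached at time $s+(U_-+U_+)/(2\ell)$.

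Let $\lambda_0$ be the joint law of this time and the midpoint. Its times lie in a single interval of length $\delta L_0(1+o(1))$, within $O(\delta)$ of $r$. The last two terms of (5.6) are the same for $\lambda_-$, $\lambda_0$ and $\lambda_+$. Average (4.5), and use Jensen's inequality and (5.5):
$$\begin{aligned}\widehat H(\lambda_0)&\ge N\log\frac{e^{\widehat H(\lambda_-)/N}+e^{\widehat H(\lambda_+)/N}}2+\frac{kh^2}2-o(1)\\&\ge\log\delta+N\log L_0+\frac{kh^2}2-o(1).\end{aligned}$$

*Removing the thickness.* Let $\nu^\delta$ be the spatial marginal of $\lambda_0$. The conditional entropy of the time is at most $\log(\delta L_0)+o(1)$. By (5.4),
$$H_r(\nu^\delta)\ge\widehat H(\lambda_0)-\log(\delta L_0)-o(1)\ge n\log L_0+kh^2/2-o(1).$$
The endpoint laws of the chosen segments tend to $\nu_\pm$. Their mean squared length tends to $4h^2\int\ell^2d\eta=W_2^2(\nu_-,\nu_+)$. So any limit point of $\nu^\delta$ is a midpoint, and upper semicontinuity of $H_r$ finishes the proof. ∎

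### 5.3. Packing in dimension $n$

**Lemma 5.3.** Let $s<r'<r$ lie in $\mathbb T$, and put $q=(r'-s)/(r-s)$. Let $\eta$ be a probability on $G$ with speeds in $\Lambda$, such that $\eta_s\le\mathfrak n_s/b_0$ and $\eta_r\le\mathfrak n_r/b_1$. Then $k(r-s)^2\le n\pi^2$. If this inequality is strict, and the restriction of $\eta$ to $[s,r]$ is trapped by $B$ at time $r'$, then
$$\mathfrak n_{r'}(B)^{1/n}\ge\sigma^{(1-q)}_{k,n}(r-s)\,b_0^{1/n}+\sigma^{(q)}_{k,n}(r-s)\,b_1^{1/n}.$$

*Proof.* Take a grid $r_j=s+jh$, $0\le j\le M$, that ends at $r$ and contains $r'$. Among reroutings on $[s,r]$, maximize $\sum_jH_{r_j}(\eta_{r_j})$. The maximum is attained, and it is finite by Lemma 4.2.

For the maximizer put $E_j=e^{H_{r_j}(\eta_{r_j})/n}>0$. Define $k_h$ by $\cos(h\sqrt{k_h/n})=e^{-kh^2/(2n)}$, using the branch with $k_h\to k$ as $h\to0$. Maximality and Lemma 5.2 give
$$E_{j-1}+E_{j+1}\le2\cos\big(h\sqrt{k_h/n}\big)E_j.$$
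Let $S_j$ solve the corresponding equality with $S_0=0$ and $S_1=1$. As long as $S_j\ge0$, the Wronskian $S_{j+1}E_j-S_jE_{j+1}$ is nondecreasing in $j$. It starts at $E_0>0$. By induction, $S_1,\dots,S_M>0$, and hence $k_h(r-s)^2<n\pi^2$. We also get
$$\frac{E_j}{S_j}-\frac{E_{j+1}}{S_{j+1}}\ge\frac{E_0}{S_jS_{j+1}},$$
with equality for solutions of the recurrence. Summation yields
$$E_{qM}\ge\sigma^{(1-q)}_{k_h,n}(r-s)E_0+\sigma^{(q)}_{k_h,n}(r-s)E_M.$$
Finally, $E_0^n\ge b_0$, $E_M^n\ge b_1$ and $E_{qM}^n\le\mathfrak n_{r'}(B)$. Let $h\to0$. ∎

Now fix a plan $\eta$ from $\mu_0$ to $\mu_1$, obtained by applying Lemma 4.2 from both ends to some midpoint. For all $s<\frac12<s'$,
$$\big(\gamma_s,(1-2s)^C/\rho_0(\gamma_0)\big)\quad\text{and}\quad\big(\gamma_{s'},(2s'-1)^C/\rho_1(\gamma_1)\big)\quad\text{fit }m.\tag{5.7}$$
Restrict $\eta$ to a short interval of speeds and to bounded values of $\rho_i(\gamma_i)$. Apply the first assertion of Lemma 5.3 with $r=s'$, and let $s\to0$ and $s'\to1$. We find that
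$$K\ell^2\le n\pi^2\qquad\eta\text{-almost everywhere}.\tag{5.8}$$
Thus, for fixed $s$ and $s'$, all distortion coefficients in the next proposition are bounded.

**Proposition 5.4.** Let $s<r'<r$ and $q$ be as in Lemma 5.3. Consider a measure on $G$ satisfying (5.8), with marks such that $(\gamma_s,v)$ fits $\mathfrak n_s$ and $(\gamma_r,w)$ fits $\mathfrak n_r$. It has a marked rerouting on $[s,r]$ for which $(\gamma_{r'},w')$ fits $\mathfrak n_{r'}$, where
$$(w')^{1/n}=\sigma^{(1-q)}_{K,n}\big((r-s)\ell\big)\,v^{1/n}+\sigma^{(q)}_{K,n}\big((r-s)\ell\big)\,w^{1/n}.$$

*Proof.* Partition the positive speeds into countably many intervals $\Lambda$, each bounded away from zero, on which $K\ell^2$ oscillates by at most $\varepsilon$. Since the speed is a function of $(s,\gamma_s)$, rerouting preserves these classes. For each class, Lemma 5.3 verifies (T) with $p=n$. So Proposition 4.1 applies, with $k\ge K\ell^2-\varepsilon$ in the coefficients.

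On constant geodesics, $\kappa=1$ and $w'\le(1-q)v+qw$, so no rerouting is needed.

At time $r'$, different classes occupy disjoint sets, because the speed is a function of $(r',\gamma_{r'})$. Their sum therefore fits $\mathfrak n_{r'}$. Let $\varepsilon\to0$ and use the compactness of the set of marked reroutings. ∎

## 6. Proof of Theorem A

### 6.1. Inequality $(\star)$ for $N\ge2$

Keep the plan $\eta$ from (5.7). Put $q_j=j/M$, $r_j=s+q_j(s'-s)$, and $\sigma(q)=\sigma^{(q)}_{K,n}((s'-s)\ell)$. Start with the marks
$$v_0=\frac{(1-2s)^C}{\rho_0(\gamma_0)},\qquad v_M=\kappa(s',\gamma_{s'})\frac{(2s'-1)^C}{\rho_1(\gamma_1)}.$$
They fit $\mathfrak n_s$ and $\mathfrak n_{s'}$ at times $s$ and $s'$, respectively.

For $j=M,M-1,\dots,2$, apply Proposition 5.4 to the times $s<r_{j-1}<r_j$. This step preserves the laws of $(\gamma_s,v_0)$ and $(\gamma_{r_j},v_j)$. It produces a mark $v_{j-1}$ that fits $\mathfrak n_{r_{j-1}}$, with
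$$v_{j-1}^{1/n}=\alpha_jv_0^{1/n}+\beta_jv_j^{1/n},\qquad\alpha_j=\frac{\sigma(1/M)}{\sigma(q_j)},\quad\beta_j=\frac{\sigma(q_{j-1})}{\sigma(q_j)}.\tag{6.1}$$
Let $\pi'$ be the final plan. Its construction does not involve $t$, $\theta$ or $\Phi$.

Later steps can change which initial particle is paired with a given later particle. We therefore need an estimate that uses only the separate laws of the pairs $(\gamma_{r_j},v_j)$.

Fix an interior grid point $t=q_i$ and a number $\theta\in(0,1)$. Fix also a bounded, continuous, concave, nondecreasing $\Phi$ on $[0,\infty)$. Define
$$c_j=(1-\theta)\frac{\sigma(1-q_j)}{\sigma(1-t)}+\theta\frac{\sigma(q_j)}{\sigma(t)},\qquad A_j(\xi)=(1-t)\frac{\sigma(1-q_j)}{\sigma(1-t)}+t\xi\frac{\sigma(q_j)}{\sigma(t)},$$
and
$$F_j=c_j\,\Phi\bigg(\frac{\big(A_j(\xi_j)v_j\big)^{1/N}}{c_j}\bigg),\qquad\text{where }\xi_j=\xi(r_j,\gamma_{r_j}).$$

For fixed $\xi$, both $c_j$ and $A_j(\xi)$ satisfy the linear recursion in (6.1). The quantity $A_0$ does not depend on $\xi$, and every $A_j$ is nondecreasing in $\xi$. By Lemma 5.1(1), $\xi_{j-1}\ge\xi_j$ almost everywhere, since the times are good and the marginals are absolutely continuous.

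The function $(c,A,y)\mapsto c\,\Phi(A^{1/N}y^{n/N}/c)$ is concave and homogeneous of degree one, hence superadditive. So under the coupling of step $j$,
$$F_{j-1}\ge\alpha_jF_0+\beta_jF_j.$$
Equivalently,
$$\frac{\sigma(t)}{\sigma(q_{j-1})}\big(F_{j-1}-\sigma(1-q_{j-1})F_0\big)\ge\frac{\sigma(t)}{\sigma(q_j)}\big(F_j-\sigma(1-q_j)F_0\big).$$
Each term depends on only one marked point, since each point determines $\ell$. The expectations therefore telescope:
$$\mathbb EF_i\ge\mathbb E[\sigma(1-t)F_0]+\mathbb E[\sigma(t)F_M].\tag{6.2}$$

We now identify the three terms. By (5.3), $c_i=1$ and $A_i(\xi_i)=1/\kappa$. The pair $(\gamma_{r_i},v_i/\kappa)$ fits $m$. So (4.1) bounds the left side of (6.2) from above by $\int\Phi(\rho^{-1/N})d\pi'_{r_i}$, where $\rho$ is the density of $\pi'_{r_i}$.

Write $\tau(t)=t^{1/N}\sigma(t)^{n/N}$. Since $\xi_M=1/\kappa$, the terms on the right are
$$\sigma(1-t)F_0=(1-\theta)\Phi\Big(\frac{\tau(1-t)v_0^{1/N}}{1-\theta}\Big),\qquad\sigma(t)F_M=\theta\,\Phi\Big(\frac{\tau(t)(v_M/\kappa)^{1/N}}{\theta}\Big).$$
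Their expectations are taken under the fixed plan $\eta$.

Let $M\to\infty$, $s\to0$ and $s'\to1$, along a sequence for which $\pi'$ converges to a plan $\pi$. The laws of $(\gamma_0,\ell)$ and $(\gamma_1,\ell)$ under every $\pi'$, and thus under $\pi$, equal those under $\eta$. Approximate any given $t$ by grid points. Upper semicontinuity on the left and dominated convergence on the right prove $(\star)$ for $\pi$, for all $t$ and $\theta$, and for all bounded $\Phi$ as above.

Taking $\Phi=\min(y/\varepsilon,1)$ and letting $\varepsilon\to0$ shows that $\pi_t\ll m$. Taking $\Phi=\min(y,R)$ and letting $R\to\infty$ shows that the arguments of $\Phi$ on the right of $(\star)$ are integrable. In particular they are finite almost everywhere. Monotone approximation now gives $(\star)$ first for every $\Phi$ bounded below, and then for every $\Phi$.

### 6.2. Inequality $(\star)$ for $1<N<2$

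In this range we show that $X$ is essentially non-branching, so that known results apply.

Both $CD^*$ and $CD^e$ persist when $N$ increases [BS, EKS]. By §6.1, $X$ is $CD^{LV}(K,2)$. It is therefore locally doubling and supports a local Poincaré inequality [S, R2].

Apply (T), with the constants (4.4), between $B(x,t)$ and $B(x,1)$. This gives $m(B(x,2t))\ge ct^Nm(B(x,1))$. Hence $\dim_HX\le N<2$.

By Cheeger [Ch], $X$ is covered up to a null set by differentiability charts. In each chart, the minimal weak upper gradient of a Lipschitz function is a pointwise norm of its differential. By [DMR], a chart with values in $\mathbb R^k$ pushes $m$ to an absolutely continuous measure, so $k\le\dim_HX$. Thus $k\le1$. Every norm on a line is Euclidean, so $W^{1,2}(X)$ is a Hilbert space.

It follows that $X$ is $RCD^*(K,2)$ [EKS], and so it is essentially non-branching [RS]. For such spaces, either hypothesis implies $CD(K,N)$ in the pointwise form
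$$\rho_t(\gamma_t)^{-1/N}\ge\tau^{(1-t)}_{K,N}(\ell)\rho_0(\gamma_0)^{-1/N}+\tau^{(t)}_{K,N}(\ell)\rho_1(\gamma_1)^{-1/N}$$
by [EKS, Theorem 3.12], [CMi] and [Li]. Monotonicity and concavity of $\Phi$ give $(\star)$.

### 6.3. The equivalences

We have shown that each of $CD^*$ and $CD^e$ implies $(\star)$ for all $\theta$. Taking $\theta=t$ gives $CD^{LV}$, which implies $CD$ and then $CD^*$.

To obtain $CD^e$, take $\Phi=\log$ in $(\star)$. We have $\tau^{(t)}_{K,N}\ge\sigma^{(t)}_{K,N}$, and $\log\sigma^{(t)}_{K,N}(\ell)$ is convex in $K\ell^2$ [EKS, Lemma 2.11]. Hence
$$\int\log\tau^{(t)}_{K,N}(\ell)\,d\pi\ge\log\sigma^{(t)}_{K,N}(W).$$
Optimizing over $\theta$ gives $CD^e$. This proves Theorem A and completes the proof of Theorem B. ∎

## 7. Proof of Theorem C

We may take $D=\operatorname{diam}X$, so that $KD^2\le n\pi^2$ by the Bonnet–Myers theorem. We may further assume that $KD^2<n\pi^2$. Otherwise we decrease $K$ and pass to the limit at the end; the resulting normalized densities have a convergent subsequence because their intervals contain $[0,\varepsilon]$.

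Fix $D'>D$ with $KD'^2<n\pi^2$. A *Jacobi function* is a solution of $Z''+\frac KnZ=0$.

For a $1$-Lipschitz function $u$, write $x\preceq y$ if $u(y)-u(x)=d(x,y)$. This is a closed partial order. For a compact set $T$, let
$${\downarrow}T=\{x:x\preceq y\text{ for some }y\in T\}.$$
A *$\delta$-bump at $r$* is a continuous probability density supported in $[r-\delta,r+\delta]$. For a function $g$ on $\mathbb R$, write $m_g=g(u)m$.

We use the following observation twice. A coupling with $x\preceq y$ and constant distance $d(x,y)=R$ is optimal. By Jensen's inequality, all its reroutings have the same two properties. Suppose its first marginal is at most $m_g/b$. Apply Lemma 4.2 with the mark $b/g(u)$. We get a rerouting for which the measure moved through distance $\varrho<R$ is at most
$$(1-\varrho/R)^{-C}\,b^{-1}g(u-\varrho)\,m.\tag{7.1}$$
The same holds in the reverse direction.

**Lemma 7.1.** Fix $\Delta>0$. Let $g_i$ be $\delta$-bumps at $r_i$, $i=0,1$, where $2\Delta\le r_1-r_0\le D'$. Let $q$ be a measure of mass $M$ on $\{x\preceq y,\ y\in T\}$ whose marginals are at most $m_{g_i}/b_i$. Let $Z$ be the Jacobi function with $Z(r_i)=b_i^{1/n}$. Then
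$$u_\#(m|_{{\downarrow}T})\ge(1-o(1))\,MZ^n\,dr\qquad\text{on }[r_0+\Delta,r_1-\Delta].$$
The error tends to zero with $\delta$, uniformly for fixed $K,N,D',\Delta$.

*Proof.* Lift $q$ to geodesics. Reroute their initial and final segments of length $\Delta/2$ as in (7.1). Parametrize the resulting curves by $u$, and let $\eta_r$ be their distribution at level $r$. It is concentrated on ${\downarrow}T$.

Put $a_0=r_0+\delta$ and $a_1=r_1-2\delta$. Integrating (7.1) and its reverse over $0\le\varrho\le3\delta$ gives
$$\int_{a_i}^{a_i+\delta}\eta_r\,dr\le(1+o(1))\,m/b_i.$$

Fix $t\in(0,1)$, and set
$$L_0=\frac{\sigma^{(1-t)}_{K,n}(a_1-a_0)\,b_0^{1/n}}{1-t},\qquad L_1=\frac{\sigma^{(t)}_{K,n}(a_1-a_0)\,b_1^{1/n}}t,\qquad L=(1-t)L_0+tL_1.$$
For small $\lambda$, average $\eta_r/M$ over $I_i=[a_i,a_i+\lambda L_i]$. This gives two probabilities with densities at most $(1+o(1))/(M\lambda L_ib_i)$.

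These probabilities have an ordered coupling that matches the levels by the increasing affine map $I_0\to I_1$. As in Lemma 5.2, every optimal coupling is then ordered and matches the levels in the same way. So every time-$t$ interpolant is concentrated on
$${\downarrow}T\cap u^{-1}\big((1-t)I_0+tI_1\big).$$
The choice of $L_i$ gives
$$\tau^{(1-t)}_{K,N}(a_1-a_0)(L_0b_0)^{1/N}+\tau^{(t)}_{K,N}(a_1-a_0)(L_1b_1)^{1/N}=L.$$
By $CD(K,N)$, the set above has measure at least $(1-o(1))M\lambda L^N-o(\lambda)$. The interval $(1-t)I_0+tI_1$ has length $\lambda L$.

Let $\lambda\to0$. The lower right derivative of $u_\#(m|_{{\downarrow}T})$ at $r=(1-t)a_0+ta_1$ is at least $(1-o(1))ML^n$. Finally, $L=(1+o(1))Z(r)$ uniformly on the stated interval. ∎

### Step 1. An extremal function

Let $\delta<\min(\varepsilon/8,D'-D)$. Choose continuous probability densities $g_0$ and $g_1$ that are positive exactly on $(0,\delta)$ and $(\varepsilon-\delta,\varepsilon)$, respectively. Define
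$$P(u)=\int_X\int_{u(x)}^\infty g_0\,dr\,dm(x),\qquad Q(u)=\int_X\int_{-\infty}^{u(x)}g_1\,dr\,dm(x).$$
Maximize $\min\{P(u)-m(A),\,Q(u)-m(B)\}$ over all $1$-Lipschitz functions $u$. The function $d(\cdot,A)$ gives a nonnegative value. A maximizer exists by the Arzelà–Ascoli theorem, and it takes values below $\delta$ and above $\varepsilon-\delta$.

On $\{u>\delta\}$, replace $u$ by $\delta+d(\cdot,\{u\le\delta\})$. Then, on $\{u<\varepsilon-\delta\}$, replace the new function by $\varepsilon-\delta-d(\cdot,\{u\ge\varepsilon-\delta\})$. Since $X$ is geodesic, both operations preserve the Lipschitz bound. Neither decreases $P$ or $Q$.

After the first operation, every $y$ with $u(y)\ge\varepsilon-\delta$ satisfies $x\preceq y$ for some $x$ at level $\delta$. The second operation leaves $u(y)$ unchanged and can only lower $u(x)$, so the Lipschitz bound forces $u(x)$ to remain $\delta$. Thus the resulting maximizer has two properties:

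* every point with $u\ge\varepsilon-\delta$ lies above a point at level $\delta$;
* every point with $u\le\delta$ lies below a point at level $\varepsilon-\delta$.

Put $p_i=m_{g_i}(X)$. These numbers are positive, by connectedness and full support.

For a $1$-Lipschitz function $w$ and a constant $c$, the derivatives of $P$ and $Q$ in the direction $w+c-u$ cannot both be positive. Since $c$ is arbitrary,
$$\frac1{p_1}\int(w-u)\,dm_{g_1}\le\frac1{p_0}\int(w-u)\,dm_{g_0}.$$
By Kantorovich–Rubinstein duality, $\mu:=m_{g_0}/p_0$ and $m_{g_1}/p_1$ have a coupling concentrated on $\{x\preceq y\}$. In particular,
$$m_{g_1}({\downarrow}T)\le p_1\,\mu({\downarrow}T)\qquad\text{for every compact }T.\tag{7.2}$$

Apply Lemma 7.1 to this coupling, with $T=X$. Since $m(X)=1$, the numbers $p_0$ and $p_1$ stay bounded as $\delta\to0$. Pass to a subsequence along which
$$p_0^{1/n}\to Z(0),\qquad p_1^{1/n}\to Z(\varepsilon),\qquad\min u\to r_-,\qquad\max u\to r_+,$$
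where $Z$ is a Jacobi function. Then $Z\ge0$ on $[0,\varepsilon]\subset[r_-,r_+]$, and $r_+-r_-\le D$. The same application of Lemma 7.1 gives
$$\int_0^\varepsilon Z^n\le1-m(A)-m(B).\tag{7.3}$$

### Step 2. A rough bound outside the gap

Let $g$ be a $\delta$-bump at $r\in[\varepsilon,D']$. Let $g'$ be a bounded probability density supported in $[\varepsilon/2,r-\delta]$. We claim that
$$m_g(T)\le C\,m_{g'}({\downarrow}T),\tag{7.4}$$
where $C$ depends only on $K,N,D',\varepsilon$.

By Step 1, we can move $m_g|_T$ downwards through the distance $r-2\delta$. Reroute as in (7.1). For $0\le\varrho\le r+\delta-\varepsilon/2$, a distance of at least $\varepsilon/8$ remains. So the measure moved through distance $\varrho$ is at most $Cg(u+\varrho)\,m|_{{\downarrow}T}$. Integrate $g'(u)$ against this inequality, and then integrate in $\varrho$. This proves (7.4).

Taking $T=X$ and $g'$ uniform on $[\varepsilon/2,3\varepsilon/4]$, we obtain
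$$u_\#m\le C\,dr\qquad\text{on }(\varepsilon-\delta,\infty).\tag{7.5}$$

### Step 3. The sharp bound outside the gap

Fix $0<\Delta<\varepsilon/2$. Let $g$ be a $\delta$-bump at $r\in[\varepsilon+\Delta,D']$. Suppose $0<b<m_g(X)$, and put $\mu'=m_g/b$.

For every $\eta>0$, the max-flow min-cut theorem gives a compact set $T$ and a measure $q$ on $\{x\preceq y\}$, with marginals at most $\mu$ and $\mu'$, such that
$$|q|\ge\mu({\downarrow}T)+\mu'(X\setminus T)-\eta.$$
This version follows from the finite theorem. Use fine finite partitions, join two cells when they contain a related pair, and take a weak limit of the flows. Inner regularity makes $T$ compact.

The restriction of $q$ to $\{y\in T\}$ has mass at least $\mu({\downarrow}T)-\eta$. Since $|q|\le1$, we also have $\mu'(T)\ge\mu'(X)-1-\eta$. By (7.4) with $g'=g_1$, and by (7.2), the number $\mu({\downarrow}T)$ stays bounded away from zero as $\eta\to0$.

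Apply Lemma 7.1 to this restriction, with $\Delta/2$ in place of $\Delta$. Integrate against $g_1$ and use (7.2):
$$p_1\,\mu({\downarrow}T)\ge(1-o(1))\big(\mu({\downarrow}T)-\eta\big)\Big(\sigma^{(1-\varepsilon/r)}_{K,n}(r)\,p_0^{1/n}+\sigma^{(\varepsilon/r)}_{K,n}(r)\,b^{1/n}\Big)^n.$$
Divide by $\mu({\downarrow}T)$ and let $\eta\to0$. Comparing with the interpolation formula for $Z$, we get $b^{1/n}\le Z(r)+o(1)$, uniformly in $r$, $g$ and $b$. Hence
$$u_\#m\le(Z_+^n+o(1))\,dr\qquad\text{on }[\varepsilon+\Delta,D'].$$

Now use $m(B)\le Q(u)\le m(\{u>\varepsilon-\delta\})$, and bound the part below level $\varepsilon+\Delta$ by (7.5). Let $\delta\to0$ and then $\Delta\to0$. Repeat the argument for $\varepsilon-u$. We obtain
$$m(B)\le\int_\varepsilon^{r_+}Z_+^n,\qquad m(A)\le\int_{r_-}^0Z_+^n.\tag{7.6}$$

### Step 4. Conclusion

By (7.6), $Z$ is not identically zero. Since $KD^2<n\pi^2$, it has at most one zero in $[r_-,r_+]$. Shrink this interval so that $Z\ge0$ on it and both inequalities in (7.6) are equalities. By (7.3), the total integral of $Z^n$ is then at most $1$. Normalizing $Z^n$ can only increase the two tails. This proves the first assertion of Theorem C.

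Finally, let $v=m(E)\in(0,1)$ and suppose $m^+(E)<\infty$. Then $m(\overline E)=v$. Apply the first assertion to $A=\overline E$ and $B=X\setminus E^\varepsilon$. There is a point $x\in[0,\varepsilon]$ with
$$Z(x)^n\le\frac{m(E^\varepsilon)-v}{\varepsilon},\qquad v\le\int_{r_-}^xZ^n\le m(E^\varepsilon).$$
Cut off a piece at the left end of the interval and renormalize, so that the mass to the left of $x$ is exactly $v$. The mass removed tends to zero with $\varepsilon$. The resulting weighted interval is $CD(K,N)$, so
$$\mathcal I_{K,N,D}(v)\le(1+o(1))\,\frac{m(E^\varepsilon)-v}{\varepsilon}.$$
Let $\varepsilon\to0$. ∎
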